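\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{eg}[theo]{Example}
\newtheorem{rmk}[theo]{Remark}
\newtheorem{warning}[theo]{Warning}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathbb V}
\newcommand{\LL}{\mathbb L}
\newcommand{\mc}{\mathcal}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\spl}{\mathfrak{sl}}
\newcommand{\vv}{\mathbf v}
\newcommand{\vac}{|0\rangle}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Hom}{Hom}
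\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Principal divisors and simple $W$-superalgebras]{Principal divisors on Calabi--Yau threefolds and simple $W$-superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y\to X=\{xy=z^mw^n\}$ be a toric crepant resolution, with $m+n\geq2$, and let $S\subset Y$ be a principal divisor. We prove that the localized vanishing cycle cohomology $\V_S$ of the space of framed perverse coherent extensions of $\mc O_S[1]$ is a simple conformal vertex superalgebra, provided that $S$ is defined by a monomial not divisible by $zw$ or by a suitable binomial. The Hecke operators and tautological classes are the Gauss factors of one matrix pseudodifferential operator, whose coefficients are the generating fields.

For $S=\{x^\ell=0\}$ we obtain the rectangular $W$-superalgebra of $\gl_{m\ell|n\ell}$, as conjectured by Butson and Rap\v c\'ak. Binomial surfaces are not toric, and they give simple quotients at rational levels. After tensoring with a free boson, every nontrivial admissible affine vertex algebra of type $A$, and every admissible rectangular $W$-algebra of type $A$, is the cohomology of a surface $x^\ell=y^bw^d$. The surfaces $x^\ell=y^b$ give the boundary admissible levels of $\gl_{m\ell|n\ell}$. All of these algebras acquire bases indexed by crystals on a cylinder.
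\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The AGT correspondence identifies the cohomology of instanton moduli spaces with modules over $W$-algebras. Butson and Rap\v c\'ak \cite{BR} proposed an extension to toric divisors $S$ in toric Calabi--Yau threefolds, in which the cohomology is the vacuum module of a vertex algebra.

The aim of this paper is to construct such a vertex algebra structure for principal divisors in the resolutions of $xy=z^mw^n$, and to show that it persists for a family of divisors which are not toric. The latter produce the simple vertex algebras at admissible levels, which the toric theory over its field of generic parameters does not see.

The introduction is organized as follows:
\begin{itemize}
\item In Section \ref{agsec} we describe the divisors and their cohomology, and state Theorem \ref{A}.
\item In Section \ref{rtsec} we identify the vertex algebras, in Theorem \ref{B}, and discuss earlier work.
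\item In Section \ref{stsec} we indicate the physical meaning of the examples.
\item In Section \ref{sumsec} we list the contents of the remaining sections.
\end{itemize}

\subsection{Motivation from algebraic geometry}\label{agsec}
The model example is the thickened plane $z^\ell=0$ in $\C^3$. Its Hilbert schemes of points carry a vanishing cycle cohomology, which is the vacuum module of the principal $W$-algebra of $\gl_\ell$ by \cite{CCDS}. Conjecture 1.4 of \cite{BR} predicts the same phenomenon for toric divisors in more general threefolds, where sheaves can be modified along compact curves as well as at points.

Let $X=\{xy=z^mw^n\}$ with $N=m+n\geq 2$, and let $Y$ be a toric crepant resolution. The Calabi--Yau form has the same torus weight as $\theta=zw$. We consider divisors $S=\{\sigma=0\}\subset Y$, where $\sigma\in\mc O(X)$ is of one of two kinds.

\begin{defn}\label{types}
The function $\sigma$ is of \emph{monomial type} if it is a nonconstant monomial which is not divisible by $\theta$ in $\mc O(X)$. In this case $T$ denotes the two dimensional subtorus of the torus of $X$ which fixes $\theta$.

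It is of \emph{binomial type} if $\sigma=\sigma_1-\sigma_2$ for nonconstant monomials $\sigma_1,\sigma_2$ such that
\begin{enumerate}
\item no toric prime divisor of $X$ is a zero of both $\sigma_1$ and $\sigma_2$, and
\item the subgroup $T$ fixing $\theta$ and $\sigma_1/\sigma_2$ is connected, and acts nontrivially on each of $x,y,z$.
\end{enumerate}
\end{defn}

Let $\F$ be the fraction field of $H^\bullet_T(\mathrm{pt})$. We measure all weights and Chern roots in units of the weight of $z$, and write
\begin{equation}\label{weights}
\wt z=1,\qquad \wt w=-1,\qquad \wt x=-k,\qquad \wt y=k+m-n,\qquad \wt\sigma=\kappa .
\end{equation}
Thus $k$ is transcendental in monomial type and rational in binomial type, and always $k\neq0,n-m$.

The perverse coherent extensions of $\mc O_S[1]$ are described by a cyclic quiver with $N$ vertices and potential $W$, together with framing arrows $I,J$ and the potential $W_\sigma=\Tr W+J\sigma I$. Writing $\mc M_\vv$ for the space of stable framed representations of dimension $\vv$, we set
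\[ \V_S=\bigoplus_{\vv\in\N^{\Z/N}}H^\bullet_T(\mc M_\vv,\varphi_{W_\sigma})\otimes_{H_T^\bullet(\mathrm{pt})}\F . \]
This space carries Hecke operators $e_i(u),f_i(u)$ and tautological series $g_a(u)$, which we recall in Section \ref{heckesec}.

\begin{maintheorem}[\ref{mainthm}]\label{A}
Let $\sigma$ be of monomial or binomial type. Then $\V_S$ is a simple conformal vertex superalgebra, with conformal weight given by $\vv_0$, and it has a basis indexed by the crystals of Definition \ref{crystal}. It is generated by the entries of $N\times N$ matrices of fields $U_1(t),U_2(t),\dots$ with the following property. The operator
\[ \mc U=1+\sum_{r\geq1}U_r(t)(k\partial_t)^{-r}, \]
written as a $\Z\times\Z$ matrix of Fourier modes, has a Gauss decomposition $\mc U=E\,g\,\bar F$ in which
\[ g_{aa}=g_a(u),\qquad E_{i+1,i}=e_i(u),\qquad \bar F_{i,i+1}=f_i(u)/\psi^0_i(u), \]
for the scalars $\psi_i^0(u)$ of Equation \eqref{psi}. The other entries of $E$ and $\bar F$ are universal polynomials in the Hecke operators.
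\end{maintheorem}

In particular, the coefficients of $E$ generate the same algebra as the raising Hecke operators, which come from the spherical cohomological Hall algebra of $Y$. This gives a precise meaning to the ``positive half'' in the conjecture of \cite{BR}.

\subsection{Motivation from geometric representation theory}\label{rtsec}
Let $\mc W^{k'}(\ell)$ be the $W$-superalgebra of $\gl_{m\ell|n\ell}$ at level $k'$, for the even nilpotent all of whose Jordan blocks have size $\ell$, and let $\mc W_{k'}(\ell)$ be its simple graded quotient. For $\ell=1$ these are the universal and simple affine vertex superalgebras of $\gl_{m|n}$. Put $h^\vee=(m-n)\ell$.

\begin{maintheorem}[\ref{generic}, \ref{admissible}]\label{B}
There are isomorphisms of vertex superalgebras as follows.
\begin{enumerate}
\item If $\sigma=x^\ell$, then $\V_S\cong\mc W^{k'}(\ell)$, at the generic level $k'=k-(\ell-1)(m-n)$.
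\item Let $n=0$ and $\sigma=x^\ell-y^bw^d$, where $(b,d)\neq(0,0)$ and the integers $p=m\ell+d$ and $q=\ell+b$ are coprime. Then $\V_S\cong\mc W_{k'}(\ell)$ for $k'=-h^\vee+p/q$.
\item Let $m\neq n$ and $\sigma=x^\ell-y^b$, where $b\geq1$ and $q=\ell+b$ is coprime to $h^\vee$. Then $\V_S\cong\mc W_{k'}(\ell)$ for $k'=-h^\vee+h^\vee/q$.
\end{enumerate}
\end{maintheorem}

Part (1) proves the vacuum module conjectures of \cite[\S6.2]{BR} for rectangular partitions, for every resolution $Y$, including the conifold. In part (2), the conditions $p\geq m\ell$ and $q\geq\ell$ describe exactly the admissible levels of $\spl_{m\ell}$ at which the rectangular reduction of the simple affine vertex algebra is nonzero \cite{Ar}. All of these levels occur, except for the trivial case $\ell=1$, $k'=0$. For $\ell=1$ we obtain every other admissible level of $\spl_m$. The character of each algebra in Theorem \ref{B} is therefore a sum over crystals with positive coefficients.

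We do not prove the whole conjecture of \cite{BR}. Divisors which are not principal, and hence nonrectangular nilpotents, are not treated, and neither are monomials divisible by $\theta$. Nor do we compare our algebras with the kernels of screening operators defined in \cite{Bu}.

For $\C^3$ and toric $S$, the relation between cohomology and vertex algebras is due to \cite{RSYZ,CCDS}. Matrix Miura operators and their continuation in $\ell$ appear in \cite{AM,EP,Ra}, and the resulting $W_\infty$ algebra was related to the affine Yangian, for $n=0$, in \cite{GRZ}. Ueda \cite{Ue} constructed homomorphisms from affine super Yangians to the mode algebras of rectangular $W$-superalgebras, for $m,n\geq2$ with $m\neq n$ and for $m\geq3$ with $n=0$; see also \cite{Bao}. Crystal representations and their truncations come from \cite{LY}, and the Yangian action on critical cohomology which we use is that of \cite{COZZ}. The appearance of cylindric partitions at resonant parameters is known for principal $W$-algebras \cite{FFJMM,BF}. For $\ell=1$ and $n=0$, our bases should be compared with the work \cite{BMRT} on irreducible $\widehat\gl_m$-modules with dominant highest weights.

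Our method avoids any presentation of the Yangian. We show that the Miura operator satisfies a Lax equation, and read off the commutation relations of its Gauss factors. These relations determine an irreducible highest weight module for every $\kappa$. Locality is a polynomial condition on $\kappa$, so it extends from the values $\kappa=-\ell k$ to all values. It remains to prove that $\V_S$ is irreducible. For a single free boson, the formula for $g_a(u)$ is the Lax formula of Nazarov and Sklyanin \cite{NS}; a higher level $q$-analogue for $N=1$ is given in \cite{Mi}. Our Hamiltonian on a tensor product is modelled on the coproduct of \cite{GNW}, and its use to determine a triangular factor follows \cite{ABRR}.

\subsection{Motivation from string theory}\label{stsec}
The space $\V_S$ is meant to describe the local operators on M5-branes wrapping $S$ in an $\Omega$-background \cite{BR}. Deforming a monomial to a binomial breaks part of the torus, and so fixes the ratio of the $\Omega$-deformation parameters. For $n=0$, the algebras in Theorem \ref{B}(3) are, up to a free boson, those assigned in \cite{SXY} to Argyres--Douglas theories with a rectangular regular puncture. Their Schur indices therefore count sheaves on the surfaces $x^\ell=y^b$. This interpretation plays no role in the proofs.

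\subsection{Summary of results}\label{sumsec}
In Section \ref{presec} we fix notation and state the results quoted from the literature. In Section \ref{gausssec} we compute the relations among the Gauss factors of the Miura operator. In Section \ref{hwsec} we deduce that certain irreducible highest weight modules are vertex algebras. In Section \ref{geosec} we identify $\V_S$ with one of these modules, proving Theorem \ref{A}. In Section \ref{appsec} we prove Theorem \ref{B} and give an example.

\section{Preliminaries}\label{presec}

Throughout, $(s_a)_{a\in\Z}$ is an $N$-periodic sequence with $m$ entries $+1$ and $n$ entries $-1$ in each period. We write $s_a=(-1)^{|a|}$ with $|a|\in\Z/2$. Congruences are modulo $N$, and brackets are supercommutators.

\subsection{The quiver with potential}\label{quiversec}
The quiver has vertex set $\Z/N$, arrows $x_a:a\to a-1$ and $y_a:a-1\to a$, and a loop $\omega_i$ whenever $s_i=s_{i+1}$. Composing paths from right to left, the potential is
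\[ W=\sum_{s_i=s_{i+1}}s_i\,\omega_i(y_ix_i-x_{i+1}y_{i+1})+\sum_{s_i\neq s_{i+1}}s_i\,y_ix_ix_{i+1}y_{i+1}. \]
We use the following standard facts about its Jacobi algebra $\Lambda$; see \cite{Nag,MR}. It is a $3$-Calabi--Yau noncommutative crepant resolution of $X$, derived equivalent to the resolution $Y$ determined by $(s_a)$. It has central elements $z,w$. The cycles $x_ay_a$ and $y_ax_a$ equal $z$ at their vertices if $s_a=1$, and $w$ if $s_a=-1$. The loop $\omega_i$ equals $w$ if $s_i=1$, and $z$ otherwise. Each cycle occurring in $W$ equals $\theta$.

Let $P$ be the projective module at the vertex $0$. It has a basis of \emph{monomials} $z^cw^d\gamma$, where $\gamma$ is a path from $0$ consisting only of arrows $x_a$ or only of arrows $y_a$. Every path from $0$ equals a monomial. Each $P_i$ is a reflexive $\mc O(X)$-module of rank one, and $P_0=\mc O(X)$, with $x$ and $y$ the two cycles of length $N$.

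There are four gradings $\nu$ of the quiver in which $W$ has degree one. To define one, choose a letter $z$ or $w$ and a letter $x$ or $y$. Give degree one to the loops equal to the first letter, and to the arrows of the second kind whose $2$-cycle equals the first letter. Give degree zero to all other arrows. On $\mc O(X)$ these gradings are the orders of vanishing along the toric prime divisors. Two of them coincide if $mn=0$.

We lift the action of $T$ to the quiver by
\[ \wt x_a=0,\quad \wt y_a=s_a\quad(1\leq a<N),\qquad \wt x_N=-k,\quad \wt y_N=s_N+k,\qquad \wt\omega_i=-s_i . \]

\subsection{Critical cohomology and Hecke correspondences}\label{heckesec}
Let $\mc M_\vv$ be the moduli space of representations $V$ of the quiver of dimension $\vv$, with no relations imposed, together with a vector $I\in V_0$ which generates $V$ and a covector $J\in V_0^*$. It is smooth, and projective over the affine quotient. Represent each monomial of $\sigma$ by a path and put $W_\sigma=\Tr W+J\sigma I$. The torus $T$ acts on $I$ with weight zero, and on $J$ so that $W_\sigma$ is invariant.

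This is the framed quiver with potential associated with the presentation $\sigma:\mc O_Y\to\mc O_Y$ of $\mc O_S$, and we use it to define $\V_S$. The localization theorem identifies $\V_S$ with $\bigoplus_\vv H^\bullet(\mc M_\vv^T,\varphi_{W_\sigma|_{\mc M_\vv^T}})\otimes\F$, compatibly with tautological classes.

\begin{rmk}
The framed quiver is symmetric, so the direct image of the constant sheaf to the affine quotient is the same for all generic stability conditions \cite[\S4]{To}. Since vanishing cycles commute with proper direct image, the graded space $\V_S$ does not depend on our choice of chamber.
\end{rmk}

For $0\leq i<N$, let $c_i(u)=\prod_\chi(u-\chi)$, where $\chi$ runs over the Chern roots of $V_i$. Extend the definition to $i\in\Z$ by $c_{i+N}(u)=c_i(u+k)$, and set
\begin{equation}\label{gdef}
g_a(u)=\frac{c_a(u+s_a)\,c_{a-1}(u-s_a)}{c_a(u)\,c_{a-1}(u)} .
\end{equation}
Define $\psi^0_0(u)=(u-\kappa)/u$ and $\psi_i^0(u)=1$ for $0<i<N$, extended by $\psi^0_{i+N}(u)=\psi^0_i(u+k)$, and
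\begin{equation}\label{psi}
\psi_i(u)=\psi_i^0(u)\,g_i(u)^{-1}g_{i+1}(u)=1+\sum_{r\geq0}\psi_{i,r}u^{-r-1}.
\end{equation}
Substituting \eqref{gdef}, we find for $0\leq i<N$ that
\begin{equation}\label{psigeo}
\psi_i(u)=\psi^0_i(u)\,\frac{\prod_{\alpha:i\to j}c_j(u+\wt\alpha)}{\prod_{\alpha:j\to i}c_j(u-\wt\alpha)},
\end{equation}
where $\alpha$ runs over the arrows of the quiver and $0\leq j<N$.

The Hecke correspondence at $i$ parameterizes a stable framed representation together with a line in its $i$th space which is killed by all arrows and by $J$. Let $\chi$ be the Chern root of this line. Convolution with a polynomial $p(\chi)$ gives a raising operator $e_i[p]$ and a lowering operator $f_i[p]$, to which we assign the parity $|i|+|i+1|$. We write $e_{i,r}=e_i[\chi^r]$ and $e_i(u)=\sum_re_{i,r}u^{-r-1}$, and likewise for $f_i$. The projection formula gives
\begin{equation}\label{R1}
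\begin{aligned}
g_i(u)\,e_i[p]&=e_i\Big[p\cdot\frac{u-\chi+s_i}{u-\chi}\Big]g_i(u),\qquad
g_{i+1}(u)\,e_i[p]=e_i\Big[p\cdot\frac{u-\chi-s_{i+1}}{u-\chi}\Big]g_{i+1}(u),\\
g_a(u)\,e_i[p]&=e_i[p]\,g_a(u)\qquad\text{for }a\not\equiv i,i+1 .
\end{aligned}
\end{equation}
We quote one relation from the action of the double of the spherical Hall algebra, which holds for any symmetric quiver and any invariant framed potential.

\begin{theo}[{\cite[\S3]{COZZ}}]\label{cozz}
After multiplying the Hecke operators by nonzero constants, which are independent of $r$ and depend on $\vv$ only through a sign, one has
\begin{equation}\label{R2}
[e_{i,r},f_{j,r'}]=-s_i\,\delta_{ij}\,\psi_{i,r+r'}\qquad(0\leq i,j<N),
\end{equation}
with $\psi_i(u)$ as in \eqref{psigeo}.
\end{theo}

We use this normalization from now on.

\subsection{Rectangular $W$-superalgebras}\label{Wsec}
Let $\mc V$ be the universal affine vertex superalgebra of $\gl_{m|n}$ for the form $k\str(ZZ')+\str Z\,\str Z'$, with currents $J^Z(t)$. Using the matrix units $e_{ab}$, put $A(t)=\sum_{a,b=1}^Ns_b\,e_{ab}\otimes J^{e_{ba}}(t)$. On $\mc V^{\otimes\ell}$ define
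\[ \mc L=(k\partial_t+A_1(t))\cdots(k\partial_t+A_\ell(t))=\sum_{r=0}^\ell U_r(t)(k\partial_t)^{\ell-r}, \]
and let $\mc W_\ell$ be the vertex subalgebra generated by the entries of the $U_r$. We define $\mc W^{k'}(\ell)$ using the form $k'\str(ZZ')+\str Z\,\str Z'$ on $\gl_{m\ell|n\ell}$.

\begin{theo}[{\cite{AM}, \cite[\S3]{Ue}, \cite{Nk}}]\label{miura}
For $k'=k-(\ell-1)(m-n)$, the Miura map is an isomorphism $\mc W^{k'}(\ell)\to\mc W_\ell$, and the entries of $U_1,\dots,U_\ell$ are strong generators.
\end{theo}

\section{The Gauss decomposition of the Miura operator}\label{gausssec}

\subsection{Overview of Section \ref{gausssec}}
In this section and the next, $\F$ is any field of characteristic zero, and $k\in\F$ is different from $0$ and $n-m$. In Section \ref{persec} we write $\mc L$ as an infinite matrix. In Section \ref{laxsec} we prove a Lax equation for it. In Section \ref{relsec} we deduce that its Gauss factors satisfy \eqref{R1} and \eqref{R2}.

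\subsection{Periodic matrices}\label{persec}
Extend the basis $\mathbf b_1,\dots,\mathbf b_N$ of $\F^{m|n}$ to a basis of $\F^{m|n}[t^{\pm1}]$ by $\mathbf b_{a+N}=t\mathbf b_a$. Let $\epsilon_{ab}\in\gl_{m|n}[t^{\pm1}]$ be the element which sends $\mathbf b_{b+jN}$ to $\mathbf b_{a+jN}$ for all $j$, and kills the other basis vectors. For $Z\in\gl_{m|n}[t^{\pm1}]$, write $\hat Z$ for the corresponding mode on $\mc V$, or its diagonal action on $\mc V^{\otimes\ell}$.

\begin{warning}
For an operator $B$ on $\F^{m|n}[t^{\pm1}]\otimes M$, we define its entries by $B(\mathbf b_b\otimes\xi)=\sum_a\mathbf b_a\otimes B_{ab}\xi$. Composition is then matrix multiplication without signs. Signs appear instead in the formula $[1\otimes\hat Z,B]_{ab}=(-1)^{|Z||a|}[\hat Z,B_{ab}]$, for $B$ even.
\end{warning}

Put $\Omega=tA(t)$, so that $\Omega_{ab}=(-1)^{|a||b|}\hat\epsilon_{ba}$. We let differential operators act on $t^{u/k}\F^{m|n}[t^{\pm1}]$. Then $kt\partial_t$ becomes the diagonal matrix $D$ with entries $D_a=u+k\lfloor(a-1)/N\rfloor$, and $t(k\partial_t+A)$ becomes $L(u)=D+\Omega$. The affine commutation relations say that
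\begin{equation}\label{equiv}
[Z\otimes1+1\otimes\hat Z,\;L]=\str(t\partial_tZ).
\end{equation}
Taking $Z=\epsilon_{pq}$, this reads
\begin{equation}\label{comm}
[\Omega_{qp},L_{ab}]=(-1)^{|p||q|+|a||p|+|a||q|}\big(\delta_{b\equiv q}L_{a,p+b-q}-\delta_{a\equiv p}L_{q+a-p,b}+r s_p\big),
\end{equation}
where the last term is present only when $a-b=p-q=rN$ with $r\in\Z$.

Choose $\varpi_a\in\Z^{\Z/N}$ so that $\varpi_{a+1}-\varpi_a$ is the $a$th basis vector. Then $\mc V$ is graded by $\N^{\Z/N}$, with $\Omega_{ab}$ of degree $\varpi_a-\varpi_b$, and the graded pieces are finite dimensional. In degree $\vv$ the conformal weight is $\vv_0$, and $\hat\epsilon_{aa}$ acts by $\vv_a-\vv_{a-1}$.

On $M=\mc V^{\otimes\ell}$ we have
\[ \mathbf L:=\mc L\,t^\ell=L_1(u+k)\,L_2(u+2k)\cdots L_\ell(u+\ell k). \]
This matrix is \emph{periodic}, meaning that $\mathbf L_{a+N,b+N}(u)=\mathbf L_{ab}(u+k)$. For $\mathbf d\in\Z^{\Z/N}$, the summands of $\bigoplus_b\mathbf b_b\otimes M_{\mathbf d+\varpi_b}$ are finite dimensional and vanish for $b\ll0$. On each such space $\mathbf L$ is a semi-infinite block matrix of the form $u^\ell(1+O(u^{-1}))$. Hence there is a unique Gauss decomposition
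\[ \mathbf L=E\,G\,F, \]
with $E$ lower unitriangular, $G$ diagonal and $F$ upper unitriangular. The factors are periodic, and their entries are Laurent series in $u^{-1}$ with coefficients in $\operatorname{End}M$. On the vacuum, $G$ acts as the scalar matrix $\Delta=\prod_{p=1}^\ell(D+pk)$. For the rest of this section we put
\[ e_i(u)=E_{i+1,i},\qquad f_i(u)=F_{i,i+1},\qquad g_a(u)=G_a/\Delta_a,\qquad\kappa=-\ell k . \]
Note that $\Delta_{i+1}/\Delta_i=\psi^0_i(u)$. Also $e_{i,0}$ and $f_{i,0}$ are the diagonal actions of $\Omega_{i+1,i}$ and $\Omega_{i,i+1}$.

\subsection{A Lax equation}\label{laxsec}
Fix a diagonal scalar matrix $h=\diag(h_a)$ with $h_{a+N}=h_a$. Choose $\eta=\diag(\eta_a)$ with $\eta_a-\eta_{a-1}=s_ah_a$, and put
\[ C=\diag\big(h_aD_a+\eta_a-\tfrac12s_ah_a\big),\qquad \rho=\sum_{a>b}(h_a-h_b)\,s_b\,\epsilon_{ab}\otimes\epsilon_{ba}. \]
The sum is over pairs $(a,b)$ modulo simultaneous translation by $N$. We number the tensor factors $0,1,\dots,\ell$, where $0$ stands for $\F^{m|n}[t^{\pm1}]$, and write $\rho_{pq}$ for the action of $\rho$ in the factors $p$ and $q$. If $\Omega_-$ and $\Omega_+$ are the strictly lower and upper triangular parts of $\Omega$, then $\rho_{01}=[h,\Omega_-]$ and $\rho_{10}=[\Omega_+,h]$.

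\begin{prop}\label{lax}
There is an even operator $K$ of degree zero on $\mc V^{\otimes\ell}$, independent of $u$, such that
\begin{equation}\label{laxeq}
(K+\Gamma^--C)\,\mathbf L=\mathbf L\,(K+\Gamma^+-C),\qquad\text{where}\quad\Gamma^-=\sum_{p=1}^\ell\rho_{0p},\quad\Gamma^+=\sum_{p=1}^\ell\rho_{p0}.
\end{equation}
\end{prop}

We first treat a single factor.

\begin{lemma}\label{laxone}
Let $K^\circ=\sum_{a=1}^N\sum_{b<a}s_ah_a\Omega_{ab}\Omega_{ba}$ and $K'=K^\circ+\frac12\sum_{a=1}^Ns_ah_a\Omega_{aa}^2$. Then
\[ (K'+\rho_{01}-C)L=L(K'+\rho_{10}-C). \]
\end{lemma}

\begin{proof}
Let $L^0$ be the diagonal part of $L$. We claim that
\begin{equation}\label{prelax}
(K^\circ+[h,\Omega_-]-hL^0-\eta)L=L(K^\circ+[\Omega_+,h]-hL^0-\eta).
\end{equation}
The diagonal entries agree because $K^\circ$ has degree zero. For $q\neq p$, apply \eqref{comm} to both factors in each term of $K^\circ$. The resulting expressions are invariant under simultaneous translation of $(a,b)$, since $D$ enters only through differences of its entries. We may therefore let $a$ range over $\Z$ and replace the congruences by equalities. This gives
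\[ [L_{qp},K^\circ]=h_q\sum_{b<q}L_{qb}L_{bp}-h_p\sum_{b<p}L_{qb}L_{bp}+{\sum_a}'h_a(-1)^{(|a|+|p|)(|a|+|q|)}L_{ap}L_{qa}+R . \]
Here $\sum'=\sum_{a>q}-\sum_{a>p}$ is a finite signed sum. The term $R$ comes from the last term of \eqref{comm}. It equals $r\sum_{a=1}^Ns_ah_a\Omega_{a,a+rN}$ if $p-q=rN$, and vanishes if $p\not\equiv q$. By \eqref{comm} again,
\[ (-1)^{(|a|+|p|)(|a|+|q|)}L_{ap}L_{qa}=L_{qa}L_{ap}+s_aL_{qp}-\delta_{p\equiv q}\,s_a\Omega_{a,a+p-q}. \]
If $p-q=rN$, then $\sum'$ covers $r$ periods, so the last term cancels $R$. Writing $\sum'=\sum_{a\leq p}-\sum_{a\leq q}$, we obtain
\begin{align*}
[L_{qp},K^\circ]={}&\sum_{b<q}(h_q-h_b)L_{qb}L_{bp}-\sum_{b<p}(h_p-h_b)L_{qb}L_{bp}\\
&-h_qL_{qq}L_{qp}+h_pL_{qp}L_{pp}+(\eta_p-\eta_q)L_{qp},
\end{align*}
which is the $(q,p)$ entry of \eqref{prelax}.

By \eqref{equiv}, the operator $\frac12\sum_{a=1}^Ns_ah_a(\epsilon_{aa}\otimes1+1\otimes\hat\epsilon_{aa})^2$ commutes with $L$. Adding it inside both parentheses of \eqref{prelax} proves the lemma.
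\end{proof}

\begin{proof}[Proof (of Proposition \ref{lax})]
Replacing $u$ by $u+pk$ changes $C$ by $pkh$, and $h\otimes1+1\otimes\hat h$ commutes with $L$. Thus Lemma \ref{laxone} holds for $L_p(u+pk)$ with the original $C$, if we replace $K'$ by $K_p=K'+pk\hat h$ acting in the factor $p$. Set
\[ K=\sum_pK_p+\sum_{1\leq p<q\leq\ell}\rho_{pq},\qquad B_p=K-C+\sum_{1\leq q<p}\rho_{q0}+\sum_{q\geq p}\rho_{0q}. \]
Only matrix units with $a\not\equiv b$ occur in $\rho$, and these have zero supertrace. By \eqref{equiv}, the operators $\rho_{0q}+\rho_{pq}$ for $q>p$, and $\rho_{q0}+\rho_{qp}$ for $q<p$, commute with $L_p$. Hence $B_pL_p=L_pB_{p+1}$. Composing these identities gives \eqref{laxeq}.

The composition is legitimate. Indeed, $\rho$ lowers the degree of its first factor and raises that of its second. Apply an entry of $L_1\cdots L_{p-1}B_pL_p\cdots L_\ell$ to a fixed vector. The degree transferred by a term of $B_p$ is then bounded either by the initial degree of a factor $q<p$, or by the final degree of a factor $q\geq p$. Consequently the degree change caused by each $L_q$ is bounded, and all sums are finite.
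\end{proof}

\subsection{Relations among the Gauss factors}\label{relsec}

\begin{theo}\label{relations}
The operators $e_{i,r}$, $f_{i,r}$ and $g_a(u)$ on $\mc V^{\otimes\ell}$ satisfy \eqref{R1} and \eqref{R2}, with $\kappa=-\ell k$.
\end{theo}

\begin{proof}
Substituting $\mathbf L=EGF$ in \eqref{laxeq} gives
\[ E^{-1}(K+\Gamma^--C)E\cdot G=G\cdot F(K+\Gamma^+-C)F^{-1}. \]
The left side is lower triangular and the right side is upper triangular, so both are diagonal. Therefore
\[ [K,G]=0,\qquad(K+\Gamma^--C)E=E(K-C),\qquad F(K+\Gamma^+-C)=(K-C)F . \]
Write $C_{i+1}-C_i=\alpha_iu+\gamma_i$, where $\alpha_i=h_{i+1}-h_i$. The matrices $\Gamma^\pm$ do not depend on $u$. The entries adjacent to the diagonal thus give
\begin{equation}\label{shift}
[K,e_{i,r}]=\alpha_ie_{i,r+1}+\gamma_ie_{i,r},\qquad[K,f_{i,r}]=-\alpha_if_{i,r+1}-\gamma_if_{i,r}.
\end{equation}

Next take $Z=\epsilon_{i,i+1}$. It has zero supertrace because $N\geq2$, so $[\hat Z,\mathbf L]=\mathbf LZ-Z\mathbf L$ by \eqref{equiv}. Equivalently,
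\begin{equation}\label{chev}
E^{-1}[\hat Z,E]+[\hat Z,G]G^{-1}+G[\hat Z,F]F^{-1}G^{-1}=GFZF^{-1}G^{-1}-E^{-1}ZE .
\end{equation}
If $E^{(1)}$ is the subdiagonal part of $E$, then $E^{-1}ZE$ is the sum of $Z$, the diagonal matrix $ZE^{(1)}-E^{(1)}Z$, and a strictly lower triangular matrix. We have $e_{i,0}=(-1)^{|i||i+1|}\hat Z$. The diagonal and superdiagonal parts of \eqref{chev} therefore read
\begin{equation}\label{base}
\begin{gathered}
{}[e_{i,0},G_i]=-s_ie_i(u)G_i,\qquad[e_{i,0},G_{i+1}]=s_{i+1}e_i(u)G_{i+1},\qquad[e_{i,0},G_a]=0\quad(a\not\equiv i,i+1),\\
[e_{i,0},f_j(u)]=s_i\delta_{ij}\,(1-G_i^{-1}G_{i+1})\qquad(0\leq i,j<N).
\end{gathered}
\end{equation}
Choose $h$ with $\alpha_i\neq0$. By \eqref{shift}, the operation $\alpha_i^{-1}(\ad K-\gamma_i)$ sends $e_i[p]$ to $e_i[\chi p]$. Since $K$ commutes with $G$, applying this operation repeatedly to the first line of \eqref{base} gives \eqref{R1}.

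The second line of \eqref{base} is \eqref{R2} for $r=0$. Suppose that \eqref{R2} holds for some $r$ and all $r'$. Its right side commutes with $K$, so \eqref{shift} gives
\[ \alpha_i[e_{i,r+1},f_{j,r'}]=\alpha_j[e_{i,r},f_{j,r'+1}]+(\gamma_j-\gamma_i)[e_{i,r},f_{j,r'}]. \]
This proves \eqref{R2} for $r+1$.
\end{proof}

\begin{prop}\label{universal}
The coefficients of the entries of $E$ are homogeneous noncommutative polynomials in the $e_{i,r}$, and those of $F$ are homogeneous noncommutative polynomials in the $f_{i,r}$. These polynomials can be chosen over $\mathbb Q[k^{\pm1}]$, independently of $\ell$.
\end{prop}

\begin{proof}
The strictly lower triangular part of \eqref{chev} is
\[ [\hat Z,E]=EZ-ZE+E\,(ZE^{(1)}-E^{(1)}Z). \]
Take $i=a$ and consider the entry $(a,b)$, with $a>b$. It expresses
\[ E_{a+1,b}-\delta_{b\equiv a+1}E_{a,b-1} \]
as a polynomial in $e_{a,0}$ and in entries at distance at most $a-b$ from the diagonal. We argue by induction on the distance $j=a+1-b$. If $N\nmid j$, this determines $E_{b+j,b}$. If $N\mid j$, it determines $E_{b+j,b}-E_{b+j-1,b-1}$ for every $b$. Summing over a period then determines $E_{b+j,b}(u+k)-E_{b+j,b}(u)$. Since $k\neq0$ and $E_{b+j,b}=O(u^{-1})$, this difference determines the coefficients of $E_{b+j,b}$ recursively.

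For $F$, use \eqref{chev} with $Z=\epsilon_{i+1,i}$. If $F^{(1)}$ is the superdiagonal part of $F$, the strictly upper triangular part of that identity is $[\hat Z,F]=FZ-ZF-(F^{(1)}Z-ZF^{(1)})F$. The same induction applies.
\end{proof}

\section{Vertex algebras from highest weight modules}\label{hwsec}

\subsection{Overview of Section \ref{hwsec}}
In Section \ref{hwdefsec} we define highest weight modules for the relations \eqref{R1} and \eqref{R2}, and construct fields on them. In Section \ref{interpsec} we prove that the irreducible ones are vertex algebras.

\subsection{Highest weight modules}\label{hwdefsec}

\begin{defn}
A \emph{highest weight module of weight} $\kappa\in\F$ is an $\N^{\Z/N}$-graded vector space with the following data. It has operators $e_{i,r}$ and $f_{i,r}$, for $0\leq i<N$, of degrees $\pm(\varpi_{i+1}-\varpi_i)$, and series $g_a(u)=1+O(u^{-1})$ of degree zero with $g_{a+N}(u)=g_a(u+k)$. These satisfy \eqref{R1} and \eqref{R2}. It is generated by a nonzero vector $\vac$ of degree zero, with $g_a(u)\vac=\vac$.
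\end{defn}

Such a module is spanned by the words in the $e_{i,r}$ applied to $\vac$. The relations give formulas for the action of $g_a(u)$ and $f_{i,r}$ on these words, with coefficients polynomial in $\kappa$. The same formulas define a highest weight module on the free span of the words, which surjects onto every other one. Its quotient by the largest graded submodule not containing $\vac$ is the unique graded irreducible highest weight module of weight $\kappa$. We denote it by $\LL_\kappa$.

On any highest weight module, define periodic matrices $E$ and $F$ by the polynomials of Proposition \ref{universal}, and put
\[ \bar F_{ab}=F_{ab}\prod_{a\leq i<b}\psi^0_i(u)^{-1},\qquad g=\diag(g_a(u)),\qquad\mc U=E\,g\,\bar F . \]
Each entry of $\mc U$ is a finite sum on each graded piece. The matrix $\mc U$ is periodic and equals $1+O(u^{-1})$, so it has a unique expansion
\[ \mc U=1+\sum_{r\geq1}t^rU_r(t)\prod_{p=1}^r(D+pk)^{-1}=1+\sum_{r\geq1}U_r(t)(k\partial_t)^{-r}, \]
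where the $U_r(t)$ are $N\times N$ matrices of formal distributions independent of $u$. By the grading, their entries are fields.

On $\mc V^{\otimes\ell}$ we have $E\,g\,\bar F=\mathbf L\Delta^{-1}=\mc L\,(k\partial_t)^{-\ell}$. Hence these $U_r$ agree with those of Section \ref{Wsec}, and vanish for $r>\ell$. The modes of the $U_r$ and the coefficients of $e_i,f_i,g_a$ can be expressed in terms of one another on each graded piece. By Theorem \ref{relations}, it follows that $\mc W_\ell$ is a highest weight module of weight $-\ell k$.

\subsection{Interpolation}\label{interpsec}

\begin{theo}\label{vertex}
For every $\kappa\in\F$, the space $\LL_\kappa$ is a simple conformal vertex superalgebra, with vacuum $\vac$ and conformal weight $\vv_0$, generated by the entries of the $U_r(t)$. For $\kappa=-\ell k$ it is the simple graded quotient of $\mc W_\ell$.
\end{theo}

Call a \emph{universal operator} a homogeneous sum of words in the coefficients of $e_i,f_i,g_a$, with coefficients in $\F[\kappa]$, such that on each degree all but finitely many words vanish for degree reasons. The modes of the $U_r$, their products, and the modes of their normally ordered products are universal operators.

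\begin{lemma}\label{interp}
If a universal operator $B$ vanishes on $\mc W_\ell$ for every $\ell\geq1$, then it vanishes on $\LL_\kappa$ for every $\kappa$. The same holds for the vector $B\vac$.
\end{lemma}

\begin{proof}
For words $B_1,B_2$ in the generators, the coefficient of $\vac$ in $B_1BB_2\vac$ is computed from the relations alone, and is a polynomial in $\kappa$. It vanishes at the infinitely many points $-\ell k$, so it is zero. Thus $BB_2\vac$ generates a graded submodule not containing $\vac$, and vanishes in $\LL_\kappa$. For the last assertion take $B_2=1$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{vertex})]
On $\mc V^{\otimes\ell}$ we have $U_1=\sum_pA_p$ and $U_2=\sum_{p<q}A_pA_q+k\sum_p(p-1)\partial A_p$. Consider the field
\[ \mathsf T(t)=\frac{\str{:}U_1U_1{:}-2\str U_2}{2(k+m-n)}=\sum_p\frac{\str{:}A_pA_p{:}-2k(p-1)\,\partial\str A_p}{2(k+m-n)} . \]
Our form differs from the critical one by $(k+m-n)\str(ZZ')$, so the quadratic terms are the Sugawara fields of the factors. The zero modes of the currents $\str A_p$ act by zero. Therefore $\mathsf T$ is a Virasoro field, with central charge polynomial in $\ell$. Its mode $\mathsf T_{-1}$ is the translation operator and $\mathsf T_0$ is the conformal weight.

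The following statements hold on every $\mc W_\ell$.
\begin{enumerate}
\item $(t-t')^{r+r'}$ kills the bracket of any entry of $U_r(t)$ with any entry of $U_{r'}(t')$. This holds because conformal weights are nonnegative.
\item $U_r(t)\vac$ has no negative powers of $t$, and $\mathsf T_{-1}\vac=0$.
\item $[\mathsf T_{-1},U_r(t)]=\partial_tU_r(t)$, and the modes of $\mathsf T$ satisfy the Virasoro relations.
\item In degree $\vv$, the operator $\mathsf T_0$ acts by $\vv_0$, and the zero mode of $s_a(U_1)_{aa}$ acts by $\vv_a-\vv_{a-1}$.
\end{enumerate}
The bounds in these statements do not depend on $\ell$. By Lemma \ref{interp}, applied in each degree, they hold on $\LL_\kappa$.

The modes of the $U_r$ generate $\LL_\kappa$ from $\vac$, since $e_i$, $f_i$ and $g_a$ are recovered from $\mc U$ by Gauss decomposition. The existence theorem for vertex algebras \cite[Theorem 1.5]{DSK} now gives the asserted conformal vertex superalgebra structure. An ideal is graded by (4), and is stable under $e_i,f_i,g_a$. So it is zero or the whole space.

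Finally, the surjection $\mc W_\ell\to\LL_{-\ell k}$ intertwines the generating fields, and is thus a homomorphism of vertex superalgebras.
\end{proof}

\section{The cohomology of principal divisors}\label{geosec}

\subsection{Overview of Section \ref{geosec}}
We return to the geometric setting, with $\sigma$ as in Definition \ref{types}. In Section \ref{cryssec} we define crystals. In Section \ref{fixsec} we show that they index the $T$-fixed critical points, and that these points are nondegenerate. In Section \ref{irrsec} we prove that $\V_S$ is irreducible and deduce Theorem \ref{A}.

\subsection{Crystals}\label{cryssec}
Put $\bar P=P$ in monomial type and $\bar P=P/\sigma P$ in binomial type. A \emph{position} is a pair $p=(i,\chi)$ of a vertex and a weight of $T$. We write $\bar P_p$ for the corresponding weight space. The arrows make the set of positions into a connected infinite quiver. We call $p_0=(0,0)$ the \emph{origin} and $p_\sigma=(0,\kappa)$ the \emph{pit}.

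Let $\deg$ be a combination of the four gradings $\nu$ with positive integer coefficients. In binomial type we choose it so that $\deg\sigma_1=\deg\sigma_2$, which is possible by Definition \ref{types}(1). Every arrow has positive degree, and $\bar P$ is graded by $\deg$.

\begin{lemma}\label{thin}
Each $\bar P_p$ is a free $\C[\theta]$-module of rank one, generated by a monomial. At the pit the generator is $\sigma$ in monomial type and $\sigma_1$ in binomial type. In particular, every monomial of weight $\kappa$ in $\mc O(X)$ has degree at least $\deg\sigma$.
\end{lemma}

\begin{proof}
In monomial type, two monomials at the same position differ by a power of $\theta$, and $\theta\nmid\sigma$. The assertions follow.

In binomial type, $\sigma$ does not vanish identically on any toric divisor of $X$. Since $P_i$ is reflexive, $\theta$ is a nonzerodivisor on $P_i/\sigma P_i$. Thus $\bar P$ embeds in $\bar P[\theta^{-1}]$, which has as a basis the Laurent monomials modulo multiplication by $\sigma_1/\sigma_2$. As $T$ is connected, two of these classes have the same position exactly when they differ by a power of $\theta$. Degrees in $\bar P$ are bounded below, which proves the first assertion.

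A monomial of $\mc O(X)$ at the pit has the form $\sigma_1^{1-r}\sigma_2^r\theta^j$ with $r,j\in\Z$. If $r\geq1$, apply a grading $\nu$ with $\nu(\sigma_1)>0=\nu(\sigma_2)$. If $r\leq0$, apply one with $\nu(\sigma_2)>0=\nu(\sigma_1)$. In either case we get $j\geq0$.
\end{proof}

\begin{defn}\label{crystal}
A \emph{crystal} is a finite set $\lambda$ of monomials of $\bar P$ whose complement spans a submodule $\mc I_\lambda$, and which in monomial type does not contain $\sigma$. Its elements are called \emph{atoms}. We write $v_p$ for the number of atoms at the position $p$.
\end{defn}

Monomials which are equal in $\bar P$ are identified here. In binomial type the positions lie on a cylinder rather than in a plane. A crystal is determined by the numbers $v_p$, because $(\mc I_\lambda)_p=\theta^{v_p}\bar P_p$.

An arrow $\alpha:p\to p'$ sends the monomial generator of $(\mc I_\lambda)_p$ to $\theta^{e(\alpha)}$ times that of $(\mc I_\lambda)_{p'}$, for some $e(\alpha)\geq0$. Along a cycle occurring in $W$ these exponents sum to one, so $e(\alpha)\in\{0,1\}$.

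\subsection{Fixed points}\label{fixsec}

\begin{prop}\label{fixed}
The critical points of $W_\sigma$ on $\bigsqcup_\vv\mc M_\vv^T$ are the points with $V=\bar P/\mc I_\lambda$ and $J=0$, for $\lambda$ a crystal. Each of them is nondegenerate. Hence $\V_S$ has a basis $|\lambda\rangle$ indexed by crystals, on which the Chern roots of $V_i$ act by the weights of the atoms at the vertex $i$.
\end{prop}

We need a rigidity statement. In monomial type it is familiar from \cite{Sz,MR}.

\begin{lemma}\label{reduced}
The scheme of finite dimensional $T$-graded quotients of $\bar P$ is discrete and reduced, and its points are quotients by monomial submodules.
\end{lemma}

\begin{proof}
Consider a flat family over a local Artin $\C$-algebra. By Lemma \ref{thin}, the kernel at $p$ is generated by a monic polynomial $\pi_p(\theta)$. Let $\alpha:p\to p'$ be an arrow, acting on the generators of $\bar P$ by $\theta^e$. The rest of a cycle of $W$ through $\alpha$ acts by $\theta^{1-e}$. So there are monic polynomials $\pi,\pi'$ with
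\[ \theta^e\pi_p=\pi_{p'}\pi,\qquad\theta^{1-e}\pi_{p'}=\pi_p\pi' . \]
Then $\pi\pi'=\theta$, so $\{\pi,\pi'\}=\{1,\theta\}$. Thus $\pi_p$ is a power of $\theta$ if and only if $\pi_{p'}$ is. The quiver of positions is connected and $\pi_p=1$ for almost all $p$. Hence every $\pi_p$ is a power of $\theta$.
\end{proof}

\begin{proof}[Proof (of Proposition \ref{fixed})]
A critical point with $J=0$ is a graded quotient of $P/\sigma P$. By Lemma \ref{reduced} these are the crystals. We first show that they are nondegenerate.

Let $\mc I'$ be the kernel of $P\to V$. The fixed component containing the point is the total space of the bundle $V_{p_\sigma}^*$ over its locus $J=0$. The Hessian of $W_\sigma$ has the block form
\[ \begin{pmatrix}\mathsf A&\mathsf B^*\\ \mathsf B&0\end{pmatrix}, \]
where $\mathsf A$ is the Hessian of $\Tr W$ and $\mathsf B$ is the differential of the section $\sigma I$ of $V_{p_\sigma}$. The critical scheme of $\Tr W$ on the locus $J=0$ is the scheme of quotients of $P$. So $\ker\mathsf A=\Hom_\Lambda(\mc I',V)^T$, and on this space $\mathsf B$ is evaluation at $\sigma$. By Lemma \ref{reduced}, $\ker\mathsf A\cap\ker\mathsf B=0$.

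We claim that $\mathsf B$ maps $\ker\mathsf A$ onto $V_{p_\sigma}$. In monomial type $V_{p_\sigma}=0$ by Lemma \ref{thin}. In binomial type, choose $\nu$ with $\nu(\sigma_1)\neq\nu(\sigma_2)$, and let $\partial_\nu$ multiply each monomial by its $\nu$-degree. By the Leibniz rule, $\xi\mapsto\theta^j\partial_\nu\xi$ defines a $T$-invariant $\Lambda$-linear map $\mc I'\to V$ for each $j\geq0$. It sends $\sigma$ to $(\nu(\sigma_1)-\nu(\sigma_2))\theta^j\sigma_1$. These vectors span $V_{p_\sigma}$ by Lemma \ref{thin}, which proves the claim.

Now suppose that $\mathsf A\xi+\mathsf B^*J=0$ and $\mathsf B\xi=0$. Pairing the first equation with $\ker\mathsf A$ gives $J=0$. Then $\xi\in\ker\mathsf A\cap\ker\mathsf B=0$. So the Hessian is nondegenerate.

It remains to exclude critical points with $J\neq0$. Let $\C^\times$ act on the arrows by $\deg$, trivially on $I$, and on $J$ with weight $\deg\theta-\deg\sigma$. This action commutes with $T$ and rescales $W_\sigma$. The functions on the affine quotient are generated by traces of cycles and by the $J\gamma I$, for cycles $\gamma$ at $0$. On the $T$-fixed locus, $J\gamma I$ vanishes unless $\gamma$ has weight $\kappa$. In that case it has degree at least $\deg\theta>0$, by Lemma \ref{thin}.

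Since $\mc M_\vv$ is projective over the affine quotient, every $T$-fixed critical point therefore has a limit as the parameter in $\C^\times$ tends to $0$. At the limit all $J\gamma I$ vanish, so $J=0$ by stability. We have shown that such critical points are isolated in the fixed locus. Hence the original point equals its limit.

The last assertion follows by localization, since a nondegenerate critical point has one dimensional vanishing cohomology.
\end{proof}

\subsection{Irreducibility}\label{irrsec}

\begin{theo}\label{mainthm}
There is an isomorphism $\V_S\cong\LL_\kappa$ which intertwines $e_i$, $f_i$ and $g_a$. Consequently Theorem \ref{A} holds.
\end{theo}

The proof uses two lemmas.

\begin{lemma}\label{separate}
Distinct crystals have distinct joint eigenvalues under the $g_a(u)$.
\end{lemma}

\begin{proof}
Suppose that two crystals have the same eigenvalues, and let $r_a(u)$ be the ratio of their polynomials $c_a(u)$. By \eqref{gdef}, the rational function $r_a(u)/r_{a-1}(u-s_a)$ is invariant under $u\mapsto u+s_a$. It is therefore constant, and equal to $1$. Going around the quiver, we obtain $r_a(u+k)=r_{a+N}(u)=r_a(u-m+n)$. Since $k+m-n\neq0$, this forces $r_a=1$. So the numbers $v_p$ agree.
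\end{proof}

\begin{lemma}\label{pole}
Suppose that an atom at $p=(i,\chi)$ can be removed from $\lambda$. Then no atom can be added to $\lambda$ at $p$, and the eigenvalue of $\psi_i(u)$ on $|\lambda\rangle$ has a pole at $u=\chi$.
\end{lemma}

\begin{proof}
Removability means that $e(\alpha)=1$ for every arrow leaving $p$. If an atom could be added, we would also have $e(\alpha)=1$ for every arrow entering $p$. This is impossible, because the exponents sum to one along a cycle of $W$.

For a graded $\Lambda$-module $M$, the Calabi--Yau resolution of the simple right module at $p$ gives a complex
\[ M_p\longrightarrow\bigoplus_{p\to p'}M_{p'}\longrightarrow\bigoplus_{p'\to p}M_{p'}\longrightarrow M_p \]
computing $\operatorname{Tor}$ with that module. Let $\mathrm{eu}(M)$ be its Euler characteristic, with the last term in homological degree zero. We have $\mathrm{eu}(P)=\delta_{p,p_0}$. In binomial type it follows that $\mathrm{eu}(\bar P)=\delta_{p,p_0}-\delta_{p,p_\sigma}$. The same formula holds in monomial type, where $p\neq p_\sigma$ because $p$ is occupied. Subtracting the contribution of $\bar P/\mc I_\lambda$ gives
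\[ \mathrm{eu}(\mc I_\lambda)=\delta_{p,p_0}-\delta_{p,p_\sigma}+\sum_{p'\to p}v_{p'}-\sum_{p\to p'}v_{p'} . \]
By \eqref{psigeo}, this is the order of the pole of $\psi_i$ at $\chi$.

We can also compute $\mathrm{eu}(\mc I_\lambda)$ using Hilbert series for $\deg$. Let $\tau$ be the variable recording powers of $\theta$. Every term of the complex is a free $\C[\theta]$-module, and equally many arrows enter and leave $p$. Up to an overall degree shift, the alternating sum of the Hilbert series is
\[ \frac{1-\sum_{\mathrm{in}}\tau^{e(\alpha)}+\sum_{\mathrm{out}}\tau^{1-e(\alpha)}-\tau}{1-\tau}=1+\sum_{\mathrm{in}}e(\alpha)-\sum_{\mathrm{out}}(1-e(\alpha)). \]
The last sum vanishes by removability. Hence the order of the pole is at least one.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{mainthm})]
On the Hecke correspondence at $i$, the two polynomials $c_i(u)$ differ by the factor $u-\chi$, and the other $c_j(u)$ agree. Hence $e_i[p]$ and $f_i[p]$ have nonzero matrix entries only between crystals which differ by a single atom $\square$ at the vertex $i$. These entries depend on the polynomial $p$ through the factor $p(\chi_\square)$.

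Take the diagonal entry of \eqref{R2} at $\lambda$. It gives
\[ \psi_i(u)-1=\sum_\square\frac{\beta_\square}{u-\chi_\square}\qquad\text{on }|\lambda\rangle, \]
where $\square$ runs over the addable and removable atoms at the vertex $i$. Up to sign, $\beta_\square$ is the product of the entries of $e_{i,0}$ and $f_{i,0}$ between $\lambda$ and $\lambda\pm\square$. By Lemma \ref{pole}, $\beta_\square\neq0$ for every removable atom.

Every nonempty crystal has a removable atom, for instance one of maximal degree. By Lemma \ref{separate}, every submodule of $\V_S$ is spanned by basis vectors. It follows that a nonzero submodule contains $|\varnothing\rangle$, and that $|\varnothing\rangle$ generates $\V_S$. By \eqref{R1} and Theorem \ref{cozz}, $\V_S$ is thus an irreducible highest weight module of weight $\kappa$, so it is isomorphic to $\LL_\kappa$.

Theorem \ref{A} now follows from Theorem \ref{vertex}, Proposition \ref{fixed}, and the definition of $\mc U$.
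\end{proof}

\section{$W$-superalgebras of surfaces}\label{appsec}

\subsection{Toric divisors and generic levels}

\begin{theo}\label{generic}
For $\sigma=x^\ell$ we have $\V_S\cong\mc W^{k'}(\ell)$, where $k'=k-(\ell-1)(m-n)$.
\end{theo}

\begin{proof}
Here $\kappa=-\ell k$ and $k$ is transcendental. By Theorems \ref{miura}, \ref{vertex} and \ref{mainthm}, it suffices to show that every nonzero homogeneous vector in $\mc W_\ell$ generates the vacuum.

Write $A_p=k^{1/2}\bar A_p$. In a Poincar\'e--Birkhoff--Witt basis, the modes of $\bar A_p$ have matrix entries polynomial in $k^{-1/2}$. At $k^{-1/2}=0$ they generate the Heisenberg superalgebra of the nondegenerate form $\str(ZZ')$. The modes of $k^{1/2-r}U_r$ are also polynomial in $k^{-1/2}$, and this field specializes to
\[ \sum_{p=1}^\ell\binom{p-1}{r-1}\partial^{r-1}\bar A_p . \]
For $j\geq r$, its modes which change the conformal weight by $\pm j$ are nonzero multiples of those of $\sum_p\binom{p-1}{r-1}\bar A_p$. The vectors $\big(\binom{p-1}{r-1}\big)_p\in\mathbb Q^\ell$ with $r\leq\min(j,\ell)$ are linearly independent, and the standard form is nondegenerate on their span.

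Consider the ordered monomials in the raising modes of the $U_r$ with $j\geq r$, applied to $\vac$, and pair them with the ordered monomials in the corresponding lowering modes. By the above, this pairing is nondegenerate in each conformal weight at $k^{-1/2}=0$. It is therefore nondegenerate for transcendental $k$. The former monomials span $\mc W_\ell$ by Theorem \ref{miura}, which completes the proof.
\end{proof}

\subsection{Binomial surfaces and admissible levels}

\begin{theo}\label{admissible}
Parts (2) and (3) of Theorem \ref{B} hold.
\end{theo}

\begin{proof}
The Laurent monomials on $X$ modulo powers of $\theta$ form a lattice with basis $x,z$. The group $T$ is connected exactly when $\sigma_1/\sigma_2$ is primitive in this lattice.

In part (2), the monomials $x^\ell$ and $y^bw^d$ vanish on different toric prime divisors. Their ratio is $x^qz^{d-mb}=x^qz^{p-mq}$ modulo $\theta$, which is primitive. Its weight must vanish, so $k=-m+p/q$. Thus $k\neq-m$. Also $k\neq0$, since otherwise $q=1$ and $p=m$, which means $b=d=0$.

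In part (3), the monomials $x^\ell$ and $y^b$ again vanish on different toric prime divisors. Their ratio is $x^qz^{-(m-n)b}$ modulo $\theta$. This is primitive because $(m-n)b\equiv-h^\vee$ modulo $q$. We get $k=-(m-n)b/q$, which is neither $0$ nor $n-m$.

In both cases $\sigma$ is of binomial type, and $\kappa=\wt x^\ell=-\ell k$. By Theorems \ref{miura}, \ref{vertex} and \ref{mainthm}, $\V_S$ is the simple graded quotient of $\mc W^{k'}(\ell)$ for $k'=k-(\ell-1)(m-n)$. This level is $-h^\vee+p/q$ in part (2), and $-h^\vee+h^\vee/q$ in part (3).
\end{proof}

At these levels the identity matrix has nonzero norm $h^\vee(k'+h^\vee)$. So $\mc W_{k'}(\ell)$ is the tensor product of a free boson with the corresponding simple $W$-superalgebra of $\spl_{m\ell|n\ell}$.

\begin{corollary}
In each case of Theorem \ref{B}, the vertex superalgebra has a basis indexed by crystals, which diagonalizes the series $g_a(u)$. If $\vv_i(\lambda)$ is the number of atoms of $\lambda$ at the vertex $i$, then its character, graded by conformal weight and by the Cartan subalgebra of $\gl_{m|n}$, is
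\[ \sum_\lambda\mathsf q^{\,\vv_0(\lambda)}\prod_{a=1}^N\mathsf z_a^{\,\vv_a(\lambda)-\vv_{a-1}(\lambda)} . \]
\end{corollary}

\begin{eg}
Let $m=2$ and $n=0$, so that $P=\C[\xi_1,\xi_2,w]$, with $x=\xi_1^2$ and $y=\xi_2^2$. A monomial lies at the vertex $0$ when its total degree in $\xi_1,\xi_2$ is even.

For $\sigma=x$, the crystals are the finite order ideals of monomials which do not contain $\xi_1^2$. Counted by atoms at the vertex $0$, they give
\[ 1+4\mathsf q+14\mathsf q^2+40\mathsf q^3+\cdots, \]
the character of the universal affine vertex algebra of $\gl_2$.

For $\sigma=x-y^2$ we have $k=-4/3$, and the monomials $\xi_1^2$ and $\xi_2^4$ are identified. The first change is in conformal weight three. For $\sigma=x$ there are four crystals whose atoms at the vertex $0$ are $1,\xi_2^2,\xi_2^4$, since $\xi_1$ and $\xi_2^5$ are both optional. For $\sigma=x-y^2$ the atom $\xi_1$ is forced and $\xi_2^5$ is excluded, so only one remains. The count becomes
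\[ 1+4\mathsf q+14\mathsf q^2+37\mathsf q^3+\cdots, \]
the character of the simple affine vertex algebra of $\spl_2$ at level $-4/3$, tensored with a free boson. The three missing crystals account for the adjoint representation generated by the singular vector of conformal weight three.
\end{eg}

\end{document}
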